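# Rank bounds width in hyperbolic 3-manifolds, and the rank gradient depends on the chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-volume orientable hyperbolic 3-manifold whose fundamental group has rank $k$ is swept out by nested sets of perimeter at most $4\pi(k-1)$. For lattices in $\mathrm{PSL}_2(\mathbb C)$, this bounds the rank gradient of a sequence of subgroups from below in terms of its local-global limit, complementing the upper bound of Abért and Tóth. We deduce that every such lattice has normal chains with trivial intersection that realize infinitely many rank gradients. This answers two problems of Abért and Tóth and shows that none of these lattices has fixed price.

## 1. Introduction

Write $d(\Gamma)$ for the minimal number of generators of a group $\Gamma$. For finite index subgroups put

$$r(\Gamma,H)=\frac{d(H)-1}{[\Gamma:H]},\qquad \mathrm{RG}(\Gamma,(\Gamma_n))=\lim_n r(\Gamma,\Gamma_n).$$

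By Schreier's inequality, $r(\Gamma,H')\le r(\Gamma,H)$ when $H'\le H$. Hence this *rank gradient*, introduced by Lackenby [La1], exists for chains. A sequence is *Farber* if its Schreier graphs converge locally to the Cayley graph. Normal chains with trivial intersection are Farber.

### Previous results

Abért and Nikolov [AN] proved that the rank gradient of a Farber chain is the cost of the associated profinite action minus one. Abért and Tóth [AT] proved that the combinatorial cost of a local-global convergent graph sequence is the cost of its limit; see also the independent work [CGS]. They obtained two consequences for arbitrary sequences.

* If the coset actions converge locally-globally to a probability measure preserving (p.m.p.) action $a$, then $\limsup r(\Gamma,\Gamma_n)\le \operatorname{gcost}(a)-1$. Here gcost is the groupoid cost, which is the usual cost for free actions.
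* If $\Gamma$ has fixed price $c$, then every Farber sequence has rank gradient $c-1$.

They asked whether the rank gradient is independent of the Farber sequence in every finitely generated group [AT, Problem 22].

A group without fixed price, an amalgam of a free group with a direct product, was constructed in October 2026 [OAI]. The expensive action there is the Bernoulli shift, which has the largest cost among free actions [AW]. That theorem therefore gives no lower bound for a rank gradient. We do not use it.

For a closed hyperbolic 3-manifold of Heegaard genus $g$ and Cheeger constant $h(M)$, Lackenby [La2] proved $h(M)\operatorname{vol}M\le 8\pi(g-1)$. See also [BCW, LLR]. The rank can be smaller than the genus [Li], and much less was known about it. White [Wh] bounded the injectivity radius in terms of the rank. Biringer and Souto proved finiteness [BS1] and structure [BS2] theorems for manifolds with bounded rank and injectivity radius bounded below. Zevenbergen [Ze] recently proved finiteness theorems for arithmetic manifolds of bounded rank. These results show that the rank tends to infinity in expanding towers, but give no linear rate. To our knowledge, no Farber sequence of positive rank gradient was known in any lattice in $\mathrm{PSL}_2(\mathbb C)$.

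### New results

**Theorem A.** *Let $M$ be a complete orientable hyperbolic 3-manifold of finite volume, and let $k=d(\pi_1M)$. There is an increasing family of sets $E_v\subset M$, $0\le v\le\operatorname{vol}M$, with*

$$\operatorname{vol}E_v=v,\qquad \operatorname{Per}E_v\le 4\pi(k-1).$$

*In particular, $h(M)\operatorname{vol}M\le 8\pi(k-1)$.*

Thus Lackenby's inequality holds with the rank in place of the genus, with the same constant.

Let $S$ be a finite symmetric generating set of $\Gamma$, and let $a$ be a p.m.p. right action on $(X,\mu)$. For $I\subset X$ put $b(I)=\sum_{s\in S}\mu\{x\in I: xs\notin I\}$. Define the *cutwidth* of $a$ by

$$\operatorname{cw}(a)=\sup_{\varepsilon>0}\ \inf\ \max_i b(I_i),$$

where the infimum is over finite measurable chains $\emptyset=I_0\subset\dots\subset I_l=X$ with all $\mu(I_i\setminus I_{i-1})<\varepsilon$.

**Theorem B.** *Let $\Gamma$ be a lattice in $\mathrm{PSL}_2(\mathbb C)$. There is $c=c(\Gamma,S)>0$ such that, whenever $[\Gamma:\Gamma_n]\to\infty$ and the coset actions converge locally-globally to $a$,*

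$$c\operatorname{cw}(a)\le\liminf_n r(\Gamma,\Gamma_n)\le\limsup_n r(\Gamma,\Gamma_n)\le \operatorname{gcost}(a)-1 .$$

*Consequently, every sequence of rank gradient zero is dispersive: no subsequential limit has a strongly ergodic component of positive measure.*

The first inequality is new, and the last is the bound from [AT]. The sequence need not be nested, normal or Farber. The final assertion says that, for these groups, the first two alternatives of the trichotomy [AT, Theorem 7] exclude each other.

**Theorem C.** *Let $\Gamma$ be a lattice in $\mathrm{PSL}_2(\mathbb C)$. The rank gradients of its normal chains with trivial intersection include $0$ and infinitely many positive numbers. In particular, $\Gamma$ does not have fixed price, and Problems 22 and 23 of* [AT] *have negative answers.*

**Corollary D.** *Let $M$ and $k$ be as in Theorem A.*

1. *If $M$ is a closed congruence arithmetic manifold, then $k-1\ge \operatorname{vol}(M)/200$.*
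2. *If $M$ contains an embedded ball of radius $r$, then $\cosh r\le 2k-1$.*

Part 1 is optimal up to the constant, by [Ge]. Part 2 answers the finite-volume case of a question of McMullen; the thick case is in [BS2]. We do not decide whether the last inequality of Theorem B is always an equality.

### Method

Represent the generators by a geodesic rose in $M$. Lift a longer and longer path in the rose to $\mathbb H^3$, and take its convex hull. We keep the projection of this hull enclosed in a set of perimeter at most $4\pi(k-1)$.

Each small enlargement of the hull may increase the perimeter slightly, and the task is to remove this excess. An area minimization provides an outer barrier. In a cover of the region inside the barrier, the hull is enclosed by surfaces of total genus at most $k$. The space between the hull and the barrier is locally CAT($-1$), so these surfaces can be straightened there, which restores the bound.

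Several ingredients have precedents. Geodesic graphs carrying $\pi_1$ are used in [Wh, BS1]. Straightening around obstacles is the idea of shrinkwrapping [CG], in the form given by Soma [So]. Lemma 3 adapts the theory of two-convex sets [ABB, AKP]. Cutting a nested sweepout with an area minimizer is a device used in [CL].

## 2. Preliminaries

Until the last paragraph of Section 5, the manifold $M=\Gamma\backslash\mathbb H^3$ is closed and $p:\mathbb H^3\to M$ is the projection. Fix generators $g_1,\dots,g_k$ with $k=d(\Gamma)\ge2$, and put

$$A=4\pi(k-1).$$

A *convex body* is a compact convex subset of $\mathbb H^3$ with nonempty interior. A *polytope* is a convex body that is the convex hull of a finite set. Elementary facts about convexity transfer from Euclidean space through the Klein model.

Inclusions between sets of finite perimeter are understood up to null sets. We use the following standard facts; see [Ma] for the general theory.

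* **(P1)** In a closed manifold, perimeter is lower semicontinuous in $L^1$, and the sets with a given perimeter bound form an $L^1$-compact family.
* **(P2)** $\operatorname{Per}(E\cup F)+\operatorname{Per}(E\cap F)\le\operatorname{Per}E+\operatorname{Per}F$.
* **(P3)** An integer-valued BV function $u$ has total variation $\sum_{l\in\mathbb Z}\operatorname{Per}\{u\ge l\}$. Hence $\operatorname{Per}q(G)\le\operatorname{Per}G$ if $q$ is a local isometry and $G$ is relatively compact. Indeed, $u(x)=\#(G\cap q^{-1}x)$ has variation at most $\operatorname{Per}G$.
* **(P4)** A bounded set containing a convex body $C$ has perimeter at least $\operatorname{Per}C$. Volume and perimeter are continuous on convex bodies in the Hausdorff metric.

**Lemma 1.** *If $C\subset C'$ are convex bodies and $p(C)\subset U\subset M$, then*

$$\operatorname{Per}(U\cup p(C'))\le \operatorname{Per}U+\operatorname{Per}C'-\operatorname{Per}C .$$

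*Proof.* Suppose first that $p$ is injective on $C'$. Then $U\cap p(C')$ lifts to a bounded set containing $C$, so its perimeter is at least $\operatorname{Per}C$. Now apply (P2).

In general, residual finiteness gives a regular cover of $M$, of finite degree $n$, in which $C'$ embeds. Add the $n$ deck translates of $C'$ to the preimage of $U$, one at a time. By the first case, each increases the perimeter by at most $\operatorname{Per}C'-\operatorname{Per}C$. Divide by $n$. ∎

Given $o\in\mathbb H^3$, let $R$ be a wedge of $k$ circles, and let $f:R\to M$ send the $i$-th circle to the geodesic loop $p([o,g_io])$. A *rose path* is the lift to $\mathbb H^3$, starting at $o$, of $f\circ\alpha$, where $\alpha$ is a piecewise linear path in $R$ starting at the vertex. The path $\alpha$ may stop or turn back inside an edge. A rose path consists of finitely many geodesic segments.

**Lemma 2.** *One can choose $o$ and an index $i$ with the following property. Every neighbourhood of $[o,g_io]$ contains a rose path whose convex hull has $o$ in its interior.*

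*Proof.* The function $x\mapsto\sum_j\cosh \operatorname{dist}(x,g_jx)$ is proper, because $\Gamma$ fixes no point at infinity. Let $o$ minimize it. In the hyperboloid model, $\cosh \operatorname{dist}(x,y)=-\langle x,y\rangle$. Differentiating at $o$ gives

$$\sum_{j=1}^k(g_jo+g_j^{-1}o)=\kappa o\qquad\text{for some }\kappa>0. \tag{1}$$

Let $V\subset\mathbb R^{3,1}$ be the span of the vectors $g_j^{\pm1}o$. Both $V$ and $g_jV$ contain the independent vectors $o$ and $g_jo$. No proper subspace containing $o$ is $\Gamma$-invariant, since $\Gamma o$ does not lie in a hyperbolic plane. Hence $\dim V\ge3$, and $V+g_iV=\mathbb R^{3,1}$ for some $i$.

Take a rose path that traverses short initial pieces of all the segments $[o,g_j^{\pm1}o]$, the segment $[o,g_io]$, and the $g_i$-translates of those initial pieces. Suppose $o$ is not interior to its hull. Then some nonzero linear functional $\ell$ vanishes at $o$ and is nonnegative on the path.

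It follows that $\ell(g_j^{\pm1}o)\ge0$ for all $j$. By (1), $\ell$ vanishes on $V$, and in particular at $g_io$. The same argument at $g_io$ shows that $\ell$ vanishes on $g_iV$. Thus $\ell=0$, a contradiction. ∎

We fix this point $o$ from now on.

## 3. Straightening around obstacles

Let $X$ be a hyperbolic 3-manifold without boundary, possibly incomplete. In a small ball about $x\in X$, a *wedge at $x$* is a nonempty intersection of two open half-spaces whose boundary planes contain $x$. The two half-spaces may coincide.

An open set $O\subset X$ is an *obstacle* if, near each $x\notin O$, it is a finite (possibly empty) union of wedges at $x$. Finite unions of obstacles are obstacles, and so are preimages of obstacles under local isometries. Our examples arise as follows.

**(O)** *Let $j_i:K_i\to X$ be finitely many locally isometric maps of polytopes. If $O=\bigcup_i j_i(\operatorname{int}K_i)$ contains the image of every vertex of every $K_i$, then $O$ is an obstacle.*

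Indeed, a point outside $O$ has finitely many preimages in the $K_i$, and each lies in the relative interior of an edge or a face.

**Lemma 3.** *Let $O\subset X$ be an obstacle. Suppose that $D=X\setminus O$ has a locally finite triangulation by geodesic simplices of finitely many isometry types. Then each component of $D$, with its path metric, is complete and locally CAT($-1$). In particular, it is aspherical.*

*Proof.* Completeness is [BH, I.7.19]. By the link criterion [BH, II.5.2], we must show that the link $\Lambda\subset S^2$ of each vertex is CAT(1).

The link $\Lambda$ is the complement of finitely many open lunes and hemispheres. Each of these removed sets is connected and has a pair of antipodal points in its closure. The links of vertices of $\Lambda$ are subcomplexes of a circle of length $2\pi$, so $\Lambda$ satisfies the link condition. By [BH, II.5.4], it remains to exclude an isometrically embedded circle $\gamma\subset\Lambda$ of length less than $2\pi$.

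Such a circle is a simple spherical polygon, and its length forces it to lie in an open hemisphere. Let $\Delta$ be the closed disc it bounds in that hemisphere. Each removed set misses $\gamma$ and cannot be contained in $\Delta$, so it misses $\Delta$. Hence $\Delta\subset\Lambda$.

Central projection takes $\Delta$ to a planar polygon, so $\Delta$ has an interior angle less than $\pi$. Cutting this corner shortens $\gamma$ within $\Lambda$, a contradiction. Asphericity follows from the Cartan–Hadamard theorem [BH, II.4.1]. ∎

**Lemma 4.** *Let $D$ be as in Lemma 3, and let $\Sigma$ be a closed connected orientable surface of positive genus. Every map $\Sigma\to D$ is homotopic in $D$ to a Lipschitz map whose area, counted with multiplicity, is at most $2\pi(|\chi(\Sigma)|+1)$.*

*Proof.* Take a one-vertex triangulation of $\Sigma$. It has $2(|\chi(\Sigma)|+1)$ triangles. Homotope its edges, relative to the vertex, to local geodesics of $D$. The boundary of each triangle then lifts to a geodesic triangle in the CAT($-1$) universal cover.

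Reshetnyak's majorization theorem [Re] fills this triangle by a 1-Lipschitz image of its solid comparison triangle in $\mathbb H^2$, isometrically on each side. The comparison triangle has area less than $\pi$. These fillings together give a map with the required area. By asphericity, it is homotopic to the original map. ∎

## 4. The enclosure estimate

Call a compact set $Z\subset M$ *balanced* if, for every $z\in Z$ and all small $r>0$, the point $z$ is interior to the convex hull of $Z\cap B(z,r)$.

**Proposition 5.** *Let $P$ be the convex hull of a rose path, and let $Q\subset\operatorname{int}P$ be a polytope with $o\in\operatorname{int}Q$. Put*

$$K_0=P,\qquad K_i=\operatorname{conv}(Q\cup g_iQ)\quad(1\le i\le k),\qquad Y=p(K_0\cup\dots\cup K_k).$$

*Let $Z$ be a nonempty balanced set disjoint from $Y$. For every $\varepsilon>0$ there is a set $U$ with*

$$p(P)\subset U\subset M\setminus Z,\qquad \operatorname{Per}U\le A+\varepsilon .$$

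We use two theorems on 3-manifolds.

* **Hyperbolization** (Thurston; see [Ka]). If a compact orientable irreducible 3-manifold has nonempty boundary and its fundamental group contains no $\mathbb Z^2$, then its interior admits a complete hyperbolic metric.
* **Tameness** [Ag1, CG]. A complete hyperbolic 3-manifold with finitely generated fundamental group is homeomorphic to the interior of a compact manifold.

*Proof.* **Step 1: the outer obstacle.** Each $z\in Z$ is interior to an arbitrarily small embedded polytope with vertices in $Z$. Choose these polytopes disjoint from $Y$, and take finitely many whose interiors cover $Z$. By (O), the union $O$ of these interiors is an obstacle.

Choose a geodesic triangulation of $M$ such that these polytopes are subcomplexes, and the $K_i$ are subcomplexes of the lifted triangulation of $\mathbb H^3$. One obtains it by cutting a Dirichlet domain along the finitely many relevant face planes and subdividing.

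The set $Y$ is connected, so it lies in one component $W$ of the subcomplex $M\setminus O$. By Lemma 3, $W$ is compact and locally CAT($-1$). So $W$ is aspherical, and $\pi_1W$ contains no $\mathbb Z^2$.

Let $\overline\Omega$ be a regular neighbourhood of $W$, thin enough to miss $Z$ and the other components of $M\setminus O$. Let $\Omega$ be its interior, so that $W=\Omega\setminus O$.

**Step 2: a tame cover.** The manifold $\overline\Omega$ is compact, orientable and aspherical, hence irreducible. It has nonempty boundary because $Z\neq\emptyset$. So hyperbolization applies to it.

The rose $f(R)$ lies in $Y\subset\Omega$. Let $q:(\Omega',o')\to(\Omega,p(o))$ be the cover corresponding to the subgroup $f_*\pi_1R\le\pi_1\Omega$. Its fundamental group is generated by $k$ elements. By tameness, $\Omega'$ is the interior of a compact manifold.

This topological conclusion is our only use of the complete metric on $\Omega$. All areas and perimeters below refer to the metric pulled back from $M$.

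**Step 3: the inner obstacle.** The map $f$ lifts to a map $f':R\to\Omega'$ based at $o'$. Each $p|_{K_i}$ lifts to a map $j_i:K_i\to\Omega'$ with $j_i(o)=o'$. Put

$$O'=\bigcup_{i=0}^k j_i(\operatorname{int}K_i).$$

We check that $O'$ contains the images of all vertices.

For $i\ge1$, the segment $[o,g_io]$ lies in $\operatorname{int}K_i$. Hence $f'(R)\subset O'$. The vertices of $K_0$ lie on its defining rose path, which $j_0$ maps into $f'(R)$ by uniqueness of lifts. So their images lie in $O'$.

For $i\ge1$, the vertices of $K_i$ lie in $Q\cup g_iQ$. We have $j_i(g_io)=o'$, because the $i$-th loop of the rose lifts to a loop. Thus $j_0$, $j_i$ and $j_i\circ g_i$ all restrict to the lift of $p|_Q$ that takes $o$ to $o'$. Therefore $j_i(Q\cup g_iQ)=j_0(Q)\subset O'$.

By (O), the set $O'$ is an obstacle. Put

$$W'=q^{-1}(W),\qquad D=W'\setminus O'=\Omega'\setminus\bigl(q^{-1}(O)\cup O'\bigr).$$

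The open set $O'$ is a union of open simplices of $W'$, so $D$ is a subcomplex of $W'$. Lemmas 3 and 4 apply to $D$.

**Step 4: a cycle of small area.** By Step 2, there is a compact submanifold $N\subset\Omega'$ whose inclusion is a homotopy equivalence and whose interior contains every $j_i(K_i)$. By Poincaré–Lefschetz duality, the genera of the components of $\partial N$ sum to at most $b_1(N)\le k$. Let $\Sigma_1,\dots,\Sigma_m$ be the components of positive genus. Then

$$m\le k,\qquad \sum_l|\chi(\Sigma_l)|\le 2(k-1).$$

Lift to $\Omega'$ the mapping cylinder deformation retraction of $\Omega$ onto $W$. It fixes $W'$, and it moves all other points within the closure of $\Omega'\setminus W'$. That closure misses the open set $O'\subset W'$. Thus $\partial N$ is homotopic into $D$ within $\Omega'\setminus O'$. Its spherical components are then null-homotopic in $D$.

Fix $n\ge1$. Take a connected $n$-fold cover of each $\Sigma_l$, and apply Lemma 4 to the resulting maps into $D$. We obtain a Lipschitz 2-cycle $\zeta$ in $D$ that is homologous to $n[\partial N]$ in $\Omega'\setminus O'$ and satisfies

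$$\operatorname{area}\zeta\le nA+2\pi k .$$

**Step 5: from the cycle to a set.** The cycle $\zeta$ bounds a finite Lipschitz 3-chain in $\Omega'$. Let $u$ be the local degree of this chain. It is a compactly supported integer-valued function. By Stokes' theorem, its total variation is at most $\operatorname{area}\zeta$.

Since $H_3(\Omega')=0$, the degree at a point off $\zeta$ can be computed from any singular chain bounded by $\zeta$. One such chain is $n[N]$ plus a chain in $\Omega'\setminus O'$. Hence $u=n$ on $O'$.

By (P3), one of the sets $G=\{u\ge l\}$ with $1\le l\le n$ has perimeter at most $A+2\pi k/n$. This set is relatively compact and contains $O'$. Put $U=q(G)$. Then $p(P)\subset U\subset\Omega\subset M\setminus Z$, and $\operatorname{Per}U\le A+2\pi k/n$ by (P3). Take $n$ large. ∎

## 5. Proof of Theorem A

Balanced sets will come from a minimization problem. For $\lambda>0$ put

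$$J(F)=\operatorname{Per}F-\lambda\operatorname{vol}F.$$

**Lemma 6.** *Let $F\subset M$ have finite perimeter, and let $\delta>0$. Suppose that $J(F')\ge J(F)$ whenever $F'\supset F$ and $\operatorname{vol}(F'\setminus F)\le\delta$. Then the support $Z$ of the measure $\operatorname{vol}|_{M\setminus F}$ is balanced.*

*Proof.* Let $z\in Z$, and let $B=B(z,r)$ be an embedded ball of volume at most $\delta$, identified with a ball in $\mathbb H^3$. Suppose that $z$ is not interior to the hull of $Z\cap B$. Then the signed distance $\psi$ to some plane through $z$ satisfies $\psi\le0$ on $Z\cap B$.

For small $\varepsilon>0$ put

$$\varphi=\psi-\varepsilon \operatorname{dist}(z,\cdot)^2,\qquad \xi=\nabla\varphi/|\nabla\varphi| .$$

As $\varepsilon\to0$, the function $\operatorname{div}\xi$ converges uniformly on $B$ to $\Delta\psi=2\tanh\psi$.

Choose $0<\tau<\varepsilon r^2/4$ so that the smooth surface $\Sigma=\{x\in B:\varphi(x)=-\tau\}$ meets the reduced boundary $\partial^*F$ in a set of area zero. Put $\Theta=\{x\in B:\varphi(x)>-\tau\}$ and $G=\Theta\setminus F$. Since $\Theta$ is a neighbourhood of $z\in Z$, we have $\operatorname{vol}G>0$.

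On $Z\cap(\Theta\cup\Sigma)$ we have $\operatorname{dist}(z,\cdot)<r/2$ and $-\tau\le\psi\le0$. Almost all of $G$ lies in this set. Thus $G\subset B(z,r/2)$, and for small $\varepsilon$ we have $|\operatorname{div}\xi|\le\lambda/2$ almost everywhere on $G$.

Up to sets of area zero, $\partial^*G$ consists of two parts. The first is the part of $\Sigma$ where $F$ has density zero, and there the outer normal is $-\xi$. The second is $\Theta\cap\partial^*F$. Call their areas $\alpha$ and $\beta$. The Gauss–Green formula gives $\int_G\operatorname{div}\xi\le\beta-\alpha$. Hence

$$\operatorname{Per}(F\cup G)-\operatorname{Per}F=\alpha-\beta\le\tfrac\lambda2\operatorname{vol}G .$$

So $J(F\cup G)<J(F)$, a contradiction. ∎

Fix $0<\delta<1$, and put $\lambda=\delta/(2\operatorname{vol}M)$. Call $F\subset M$ *reachable* if there is a finite chain

$$\emptyset=F_0\subset F_1\subset\dots\subset F_m=F,\qquad \operatorname{Per}F_i\le A+\delta,\qquad \operatorname{vol}(F_i\setminus F_{i-1})\le\delta .$$

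In a shortest such chain, any two consecutive steps add volume greater than $\delta$. Thus $m$ can be bounded in terms of $\delta$ and $\operatorname{vol}M$. By (P1), the reachable sets form an $L^1$-compact family. We will show that $M$ is reachable.

**The growing hull.** Choose open tubular neighbourhoods of the segments $[o,g_io]$, of such small radius that their total volume and total perimeter are each at most $\delta/4$. These neighbourhoods are convex. Let $T\subset M$ be the union of their projections.

By Lemma 2, one of the neighbourhoods contains a rose path whose hull $P_0$ has $o$ in its interior. Choose a polytope $Q\subset\operatorname{int}P_0$ with $o\in\operatorname{int}Q$, so small that $K_i=\operatorname{conv}(Q\cup g_iQ)$ projects into $T$ for $1\le i\le k$.

Continue this rose path indefinitely at unit speed, so that it visits every point of $\Gamma o$. Let $P_t$ be the hull of the path after additional time $t$. The convex hull of $\Gamma o$ is $\mathbb H^3$, so $p(P_{t_*})=M$ for some $t_*>0$.

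By (P4) and compactness, there is $\eta>0$, with $t_*/\eta$ an integer, such that the closed $2\eta$-neighbourhood $P_t^+$ of $P_t$ satisfies

$$\operatorname{vol}P_t^+\le\operatorname{vol}P_t+\delta/4,\qquad \operatorname{Per}P_t^+\le\operatorname{Per}P_t+\delta/4\qquad(0\le t\le t_*).$$

Neighbourhoods of convex sets are convex, so $P_{t+\eta}\subset\operatorname{int}P_t^+$.

**Claim.** *For $t=0,\eta,2\eta,\dots,t_*$ there is a reachable set $U_t\supset p(P_t)$ with $\operatorname{Per}U_t\le A$.*

*Proof.* For $t=0$ take $p(P_0)$, whose volume and perimeter are at most $\delta/4$. Given $U_t$, put

$$E=U_t\cup p(P_t^+)\cup T .$$

Lemma 1 and (P2) give $\operatorname{Per}E\le A+\delta/2$. Also $\operatorname{vol}(E\setminus U_t)\le\delta/2$. Hence $E$ is reachable. Let $F$ minimize $J$ among the reachable sets containing $E$.

The set $F$ satisfies the hypothesis of Lemma 6. To see this, suppose that $F'\supset F$, $\operatorname{vol}(F'\setminus F)\le\delta$ and $J(F')<J(F)$. Since $J(F)\le J(E)$, we get

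$$\operatorname{Per}F'\le\operatorname{Per}E+\lambda\operatorname{vol}M\le A+\delta .$$

Then $F'$ is reachable, contradicting the choice of $F$.

So the support $Z$ of $\operatorname{vol}|_{M\setminus F}$ is balanced. If $Z$ is empty, then $F=M$ and we take $U_{t+\eta}=M$.

Otherwise, $Z$ misses the open set $p(\operatorname{int}P_t^+)\cup T$, which contains $p(P_{t+\eta}\cup K_1\cup\dots\cup K_k)$. So Proposition 5 applies with $P=P_{t+\eta}$. Let $U$ minimize perimeter subject to

$$p(P_{t+\eta})\subset U\subset F .$$

Since $M\setminus Z\subset F$, Proposition 5 gives $\operatorname{Per}U\le A$.

It remains to show that $U$ is reachable. Let $(F_i)$ be a chain for $F$. Each $U\cup F_i$ is a competitor in the problem defining $U$. So (P2) gives

$$\operatorname{Per}(U\cap F_i)\le\operatorname{Per}F_i+\operatorname{Per}U-\operatorname{Per}(U\cup F_i)\le\operatorname{Per}F_i .$$

Thus $(U\cap F_i)$ is a chain for $U$, and we take $U_{t+\eta}=U$. ∎

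**Conclusion for closed manifolds.** The case $t=t_*$ shows that $M$ is reachable, for every $\delta$. For rational $v\in[0,\operatorname{vol}M]$, let $E_v^\delta$ be the last member of a fixed chain for $M$ whose volume is at most $v$. Its volume is at least $v-\delta$.

By (P1) and a diagonal argument, all the sets $E_v^\delta$ converge along some sequence $\delta\to0$. The limits $E_v$ are nested, have volume $v$, and have perimeter at most $A$. For irrational $v$, take the union of the sets with smaller rational index and use lower semicontinuity.

**Cusped manifolds.** By Thurston's Dehn filling theorem [BP, Chapter E], a cusped $M$ has closed hyperbolic fillings $M_j$ with $\operatorname{vol}M_j\to\operatorname{vol}M$. Moreover, there are compact submanifolds $C_j$ exhausting $M$ and smooth $(1+o(1))$-bi-Lipschitz embeddings $C_j\to M_j$. Each $\pi_1M_j$ is a quotient of $\pi_1M$, so it has rank at most $k$.

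Pull back the families given by the closed case, and take $L^1_{\mathrm{loc}}$ limits for rational $v<\operatorname{vol}M$. No volume escapes, because the total volumes converge. Nesting and the perimeter bound pass to the limit, and we extend to all $v$ as before. Finally, taking $v=\operatorname{vol}(M)/2$ gives the bound on $h(M)$. This proves Theorem A. ∎

## 6. Rank gradient and cost

Let $\Gamma$ now be any lattice in $\mathrm{PSL}_2(\mathbb C)$, with a finite symmetric generating set $S$. For $I\subset H\backslash\Gamma$ put $\partial I=\{(x,s)\in I\times S:xs\notin I\}$.

**Proposition 7.** *There is $C=C(\Gamma,S)$ with the following property. For every finite index subgroup $H$, the set $H\backslash\Gamma$ has a linear order in which every initial segment $I$ satisfies $|\partial I|\le C(d(H)-1)$.*

*Proof.* First let $H$ be torsion-free. Fix, independently of $H$, balls $B_0\subset B\subset\mathbb H^3$ with $sB_0\subset B$ for all $s\in S$. For a set $E\subset H\backslash\mathbb H^3$ with preimage $\widetilde E$, and a coset $x=H\gamma$, put

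$$\theta_E(x)=\frac{\operatorname{vol}(\gamma B_0\cap\widetilde E)}{\operatorname{vol}B_0},\qquad m_E(x)=\frac{\min\{\operatorname{vol}(\gamma B\cap\widetilde E),\operatorname{vol}(\gamma B\setminus\widetilde E)\}}{\operatorname{vol}B_0}.$$

The $\Gamma$-translates of $B$ have bounded overlap. So the relative isoperimetric inequality in $B$ gives $\sum_xm_E(x)\le C_1\operatorname{Per}E$, with $C_1$ independent of $H$.

Let $I(E)=\{x:\theta_E(x)>1/2\}$. If $(x,s)\in\partial I(E)$, then $m_E(x)\ge1/2$. Also $|1_{I(E)}-\theta_E|\le m_E$. Therefore

$$|\partial I(E)|\le2|S|C_1\operatorname{Per}E,\qquad \Bigl||I(E)|-\sum_x\theta_E(x)\Bigr|\le C_1\operatorname{Per}E .$$

Apply this to the family of Theorem A, and put $A_H=4\pi(d(H)-1)\ge1$. The sum $\sum_x\theta_{E_v}(x)$ increases continuously from $0$ to $[\Gamma:H]$. Select parameters at which it takes the successive integer values.

The corresponding sets $I(E_v)$ increase from $\emptyset$ to $H\backslash\Gamma$. Each has boundary of size at most $2|S|C_1A_H$, and consecutive ones differ by at most $1+2C_1A_H$ points. Insert these points one at a time. Each insertion increases the boundary by at most $|S|$, so this gives the required order.

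For general $H$, fix a torsion-free finite index subgroup $\Gamma^0\le\Gamma$ and put $H^0=H\cap\Gamma^0$. Then $d(H^0)-1\le[\Gamma:\Gamma^0](d(H)-1)$. Project the initial segments of $H^0\backslash\Gamma$ to $H\backslash\Gamma$. The images grow by at most one point at a time, and projection does not increase the size of the boundary. ∎

**Proof of Theorem B.** The upper bound is [AT, Proposition 16 and Lemma 17]. For the lower bound, pass to a subsequence along which $r(\Gamma,\Gamma_n)$ tends to its lower limit $r_0$. Fix $\varepsilon>0$ and an integer $l>1/\varepsilon$. Cut the order from Proposition 7 into $l$ intervals whose sizes differ by at most one, and regard this as an $l$-colouring of $\Gamma_n\backslash\Gamma$.

By the definition of local-global convergence, there are measurable $l$-colourings of $X$ with the same radius-one statistics up to $o(1)$. These statistics determine the measures of the colour classes and the value of $b$ on their unions. For large $n$ we obtain a chain in $X$ with increments less than $\varepsilon$ and with all $b(I_i)\le Cr_0+o(1)$. Hence $\operatorname{cw}(a)\le Cr_0$.

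Now suppose that $a$ has a strongly ergodic component $X_0$ of measure $m>0$. Every chain with increments less than $m/3$ has a member $I_i$ with $\mu(I_i\cap X_0)\in[m/3,2m/3]$. Strong ergodicity gives a uniform positive lower bound for $b$ on such sets, so $\operatorname{cw}(a)>0$. A sequence of rank gradient zero has indices tending to infinity, and all its limits have cutwidth zero. It is therefore dispersive. ∎

**Proof of Theorem C.** *A chain of positive rank gradient.* We use the following theorem of Salehi Golsefidy and Varjú [SV, Theorem 1]. Suppose that the Zariski closure of a finitely generated subgroup of $\mathrm{GL}_m(\mathbb Z[1/q_0])$ has perfect identity component. Then the Cayley graphs of its reductions modulo the square-free integers coprime to $q_0$ form a family of expanders.

By Mostow–Prasad rigidity, $\Gamma$ is conjugate into $\mathrm{PGL}_2(K)$ for a number field $K$. The adjoint representation and restriction of scalars embed $\Gamma$ in some $\mathrm{GL}_m(\mathbb Z[1/q_0])$. Its Zariski closure lies in a product of copies of $\mathrm{PGL}_2(\mathbb C)$.

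Each projection of $\Gamma$ is faithful, so it is not virtually solvable, and hence it is Zariski dense in that factor. The radical of the closure therefore projects trivially to every factor. So the identity component is semisimple, and thus perfect.

Let $\Gamma_n$ be the kernel of reduction modulo the product of the first $n$ primes not dividing $q_0$. This is a normal chain with trivial intersection and expanding quotients. Applying Proposition 7 to the initial segment of size $\lfloor[\Gamma:\Gamma_n]/2\rfloor$ gives

$$\rho:=\mathrm{RG}(\Gamma,(\Gamma_n))>0 .$$

*Other values.* By virtual fibering [Ag2, Wi], some finite index subgroup of $\Gamma$ has a surjection $\phi$ onto $\mathbb Z$ with finitely generated kernel. Let $\Delta_m$ be the normal core in $\Gamma$ of $\phi^{-1}(m\mathbb Z)$. Then

$$r(\Gamma,\Delta_m)\le r(\Gamma,\phi^{-1}(m\mathbb Z))\le d(\ker\phi)/m .$$

Adding coset representatives shows that $d(\Gamma_n)\le d(\Gamma_n\cap\Delta_m)+[\Gamma:\Delta_m]$. Hence

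$$0<\frac{\rho}{[\Gamma:\Delta_m]}\le\mathrm{RG}\bigl(\Gamma,(\Gamma_n\cap\Delta_m)_n\bigr)\le\frac{d(\ker\phi)}m .$$

As $m$ varies, these normal chains give infinitely many positive values. The normal chain $\Gamma_n'=\Gamma_n\cap\Delta_{n!}$ has rank gradient zero. This answers [AT, Problem 22] negatively. By [AN, Theorem 1], the associated free profinite actions have infinitely many different costs, so $\Gamma$ does not have fixed price.

*Problem 23.* For a finite graph $G$, let $c_L(G)$ be the least edge density of an $L$-bi-Lipschitz rewiring of $G$. The problem asks whether $c_L$ converges along every Benjamini–Schramm convergent sequence of bounded degree.

Let $G_n$ and $G_n'$ be the Cayley graphs of $\Gamma/\Gamma_n$ and $\Gamma/\Gamma_n'$. The combinatorial cost of a Farber sequence is at least one plus its rank gradient [AGN, Theorem 8]. So $\liminf c_L(G_n)\ge1+\rho$ for every $L$.

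Choose $m$ with $r(\Gamma,\Gamma_m')<\rho/2$. Take a spanning tree of $G'_m$, together with $d(\Gamma_m')$ loops at the identity labelled by generators of $\Gamma_m'$. For $n\ge m$, the lifts of these labelled edges rewire $G_n'$, with a constant $L$ independent of $n$ and with edge density at most $1+\rho/2$. Interleaving $(G_n)$ and $(G_n')$ gives a sequence that converges to the Cayley graph of $\Gamma$, along which $c_L$ does not converge. ∎

**Proof of Corollary D.** A closed congruence arithmetic hyperbolic 3-manifold has $\lambda_1\ge3/4$; see [BuS]. Buser's inequality [Bu] gives $\lambda_1\le4h+10h^2$, so $h>0.13$. Theorem A then gives $k-1\ge0.13\operatorname{vol}(M)/(8\pi)>\operatorname{vol}(M)/200$.

For part 2, continuity gives a set $E_v$ containing exactly half the volume of the ball. An equatorial disc has least area among bisections of a hyperbolic ball [BCW]. Hence $2\pi(\cosh r-1)\le4\pi(k-1)$. ∎
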